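\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title[Fast Gaussian Embeddings]{One Bit and Linear Embeddings with Gaussian Bounds, in the Time of a Fourier Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every fixed $k$ we construct a random $m\times n$ matrix $A$ that is applied to a vector in $O((m+n)\log(m+n))$ operations and satisfies
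\[
\PP\bigl((Ax_1,\dots,Ax_k)\in E\bigr)\le 2\,\PP\bigl((Gx_1,\dots,Gx_k)\in E\bigr)
\]
for all vectors $x_1,\dots,x_k$ and all Borel sets $E$, where $G$ has iid gaussian entries. Estimates proved for $G$ by union bounds or chaining therefore hold for $A$, with no logarithmic loss and no relation required between $m$ and $n$. For instance, $x\mapsto\sgn(Ax)$ has the $\delta$-RIP from any subset $K$ of the sphere into the Hamming cube once $m\gtrsim\delta^{-2}H(K)^2$, where $H$ is the hemisphere mean width. We also obtain Johnson--Lindenstrauss maps and restricted isometries with the gaussian number of rows and running time $O(n\log n)$ in the whole range $m\le n$, and a fast form of Milman's version of Dvoretzky's theorem for every norm.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This paper concerns the cost of evaluating the random maps used in one bit sensing and dimension reduction. Let $K$ be a subset of the sphere $\Sn\subset\R^n$. The examples to keep in mind are finite sets, the whole sphere, and the set $K_s$ of unit vectors with at most $s$ nonzero coordinates. Write $|\cdot|$ for the Euclidean norm, and $d(x,y)=\pi^{-1}\arccos\langle x,y\rangle$.

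An $m\times n$ matrix $A$ defines a linear map on $K$, and also the \emph{one bit map} $x\mapsto\sgn(Ax)\in\{-1,1\}^m$. The latter has the \emph{$\delta$-RIP} on $K$ if
\[
\bigl|d_H(\sgn(Ax),\sgn(Ay))-d(x,y)\bigr|\le\delta,\qquad x,y\in K,
\]
where $d_H$ is the proportion of coordinates in which two strings differ. The size of $K$ is measured by its gaussian mean width and its hemisphere mean width,
\[
\omega(K)=\E\sup_{x,y\in K}\langle g,x-y\rangle,\qquad H(K)=\E\sup_{x,y\in K}(\zeta_x-\zeta_y).
\]
Here $g$ is a standard gaussian vector, and $\zeta$ is the hemisphere process of Bilyk and Lacey \cite{BL}, a centered gaussian process with $\E(\zeta_x-\zeta_y)^2=d(x,y)$.

The benchmark for both maps is the matrix $G$ with iid standard gaussian entries \cite{Sch,PV,OR,BL}. Applying $G$ takes $mn$ operations. Since the work of Ailon and Chazelle \cite{AC}, it has been a central question whether one can keep the gaussian bounds and pay only the cost of a fast Fourier transform. The question has been studied one property at a time, and the answers either lose logarithms in $m$ or restrict its range. We treat these properties together, through the following notion.

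\begin{definition}
A random $m\times n$ matrix $A$ is \emph{$k$-dominated} if, for all $x_1,\dots,x_k\in\R^n$ and all Borel sets $E\subset(\R^m)^k$,
\[
\PP\bigl((Ax_1,\dots,Ax_k)\in E\bigr)\le2\,\PP\bigl((Gx_1,\dots,Gx_k)\in E\bigr).
\]
\end{definition}

There is no additive error here. The inequality is as useful for events of probability $e^{-m}$ as for typical ones, and so it survives any union bound.

The \emph{cost} of $T\in O(N)$ is the least number of factors in a product equal to $T$, each factor being an orthogonal map that acts on only two coordinates. The cost of a random matrix is the largest cost of its values. A signed permutation costs at most $N$, and the normalized Walsh--Hadamard matrix at most $N\log_2N$. This is our main result.

\begin{theorem}[Fast Gaussian Domination]\label{t:main}
For every $k$ there is a constant $C_k$ such that, for all $m,n\ge1$, there is a $k$-dominated $m\times n$ matrix $A$ which can be applied to a vector in $C_k(m+n)\log(m+n)$ arithmetic operations. It is $\sqrt N$ times a corner of a random matrix in $O(N)$ of cost $O(N\log N)$, where $N\le C_k(m+n)$.
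\end{theorem}

The first consequence is that Schechtman's inequality \cite{Sch} for gaussian matrices holds for a fast matrix.

\begin{theorem}[Linear Embeddings]\label{t:linear}
Let $A$ be $2$-dominated, and let $\|\cdot\|\le b|\cdot|$ be a norm on $\R^m$. For every $K\subset\Sn$ and $u\ge1$, with probability at least $1-e^{-u}$,
\[
\sup_{x\in K}\bigl|\,\|Ax\|-\E\|g\|\,\bigr|\le Cb\bigl(\omega(K)+\sqrt u\bigr).
\]
\end{theorem}

For $K=\Sn$ this is Milman's form of Dvoretzky's theorem. The $\ell^2$ and $\ell^1$ norms give the next statement.

\begin{corollary}\label{c:JL}
Let $0<\delta<1$. With probability at least $0.99$, a scalar multiple of the matrix of Theorem~\ref{t:main}, for $k=2$, preserves up to a factor $1\pm\delta$
\begin{enumerate}
\item all Euclidean distances in a given set of $p\ge2$ points, if $m\ge C\delta^{-2}\log p$;
\item the Euclidean norms of all $s$-sparse vectors, if $m\ge C\delta^{-2}s\log(en/s)$;
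\item the norms of all vectors, as a map from $\ell^2_n$ to $\ell^1_m$, if $m\ge C\delta^{-2}n$.
\end{enumerate}
In particular, the running time in \textup{(1)} and \textup{(2)} is $O(n\log n)$ whenever $m\le n$.
\end{corollary}

We compare this with earlier work. Ailon and Liberty \cite{AL} obtained (1) in time $O(n\log m)$ for $m\le n^{1/2-\gamma}$. Time $O(n\log n)$ for all $m$ was reached in \cite{AL2,KW,NPW}, with extra logarithmic factors in the number of rows. Ailon and Rauhut \cite{AR} obtained (2) for $s$ up to about $\sqrt n$. The closest result we know is that of Jain, Pillai, Sah, Sawhney and Smith \cite{JPSSS}, who achieve the gaussian number of rows in time $O(n\log n)$ as long as $m$ is smaller than $n$ by a power of $\log n$. The problem of reaching this time in the whole range is discussed in \cite{FHL}.

We turn to the one bit map, for which the preservation of norms is not enough.

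\begin{theorem}[$\delta$-RIP into the Hamming Cube]\label{t:bit}
Let $A$ be $4$-dominated, $K\subset\Sn$ and $0<\delta<1$. If
\[
m\ge C\min\bigl\{\delta^{-2}H(K)^2,\ \delta^{-3}\omega(K)^2\bigr\},
\]
then $x\mapsto\sgn(Ax)$ has the $\delta$-RIP on $K$ with probability at least $1-Ce^{-c\delta^2m}$.
\end{theorem}

One has $H(K)^2\lesssim\log|K|$, $H(K_s)^2\lesssim s\log(en/s)$ and $H(\Sn)^2\lesssim n$, see \cite{BL}. So the three values of $m$ in Corollary~\ref{c:JL} also suffice for a fast one bit map on these sets. The first bound in Theorem~\ref{t:bit} is the one conjectured for gaussian matrices in \cite{BL}. We do not assume it, and our proof covers $A=G$. The power $\delta^{-3}$ cannot be lowered even for $G$, by a theorem of Dirksen and Strachan \cite{DSt}.

Fast one bit maps were studied in \cite{YCP,OR,DS}, among other papers, with restrictions on the set or on the number of bits. Dirksen, Mendelson and Stollenwerk \cite{DMS} treat general sets by a structured matrix followed by random shifts. Theorem~\ref{t:bit} uses no shifts, and includes the range $m>n$, which is needed to tessellate the whole sphere.

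\medskip

The construction rests on an uncertainty principle. Let $P_I$ be the projection onto a set $I$ of coordinates, and for $T\in O(N)$ put
\[
\eps_T(s)=\max_{|I|,|I'|\le s}\|P_{I'}TP_I\|.
\]
For the Walsh--Hadamard matrix this is already $1$ at $s\approx\sqrt N$.

\begin{theorem}[A Fast Uncertainty Principle]\label{t:spread}
For every power of two $N\ge2$ there is $T\in O(N)$, of cost at most $CN\log N$, with $\eps_T(s)\le C(s/N)^{1/3}$ for all $1\le s\le N$.
\end{theorem}

The key step is in \S\ref{s:design}. If $T$ satisfies such a bound, then a \emph{bounded} number of factors $T$, separated by random signed permutations, imitates Haar measure on polynomials of degree proportional to $N$. In \S\ref{s:spread} we use this fact recursively to prove Theorem~\ref{t:spread}. In \S\ref{s:density} one layer of planar rotations takes us from polynomials to Borel sets. The embedding theorems are proved in \S\ref{s:embed}, and the results that we quote are stated in \S\ref{s:back}. Constants are absolute unless we say otherwise. They are large, and we have not tried to make the construction practical.

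\section{Designs from Signed Permutations}\label{s:design}

Throughout, $O$ denotes a Haar distributed element of $O(N)$.

\begin{definition}
A random $U\in O(N)$, with $U$ and $-U$ equally distributed, is a \emph{$(k,D)$-design} if
\[
|\E F(UX)|\le\tfrac32\,\E|F(OX)|
\]
for all $X\in\R^{N\times k}$ and all polynomials $F$ on $\R^{N\times k}$ of degree at most $D$.
\end{definition}

This is a relative of the approximate designs with multiplicative error of quantum information theory. There one also derives the design property from a spectral gap \cite{BHH}, and uses random permutations and signs \cite{MPSY}. We need degree proportional to $N$ after a bounded number of rounds.

\begin{proposition}\label{p:design}
For $\Lambda\ge1$ and $k\ge1$ there is $\theta(\Lambda,k)\in(0,1)$ with this property. Suppose that $D\le\theta(\Lambda,k)N$, and that $T\in O(N)$ satisfies $\eps_T(s)\le\Lambda(s/N)^{1/3}$ for $1\le s\le D$. If $g_0,\dots,g_{48}$ are independent uniform signed permutations, then
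\[
U=g_0Tg_1T\cdots Tg_{48}
\]
is a $(k,D)$-design.
\end{proposition}

Let $\mathcal P_\ell$ be the space of homogeneous polynomials of degree $\ell$ in a matrix $z\in\R^{N\times k}$ with rows $z_i$. A multi-index $\alpha$ has rows $\alpha_i\in\mathbb Z_{\ge0}^k$. Declare the monomials $e_\alpha=z^\alpha/\sqrt{\alpha!}$ to be orthonormal. This identifies $\mathcal P_\ell$ with the symmetric tensors in $(\mathbb C^N\otimes\mathbb C^k)^{\otimes\ell}$. A real $N\times N$ matrix $M$ acts by $\Gamma(M)\psi(z)=\psi(M^{\mathsf T}z)$, that is, by $(M\otimes I)^{\otimes\ell}$. Hence $\Gamma$ is multiplicative, and $\|\Gamma(M)\|\le\|M\|^\ell$.

Let $\mathcal H_\ell\subset\mathcal P_\ell$ be the common kernel of the operators $\Delta_\beta=\sum_i\partial_{z_i}^\beta$, for $\beta\in\mathbb Z_{\ge0}^k$ of degree two. The adjoint of $\Delta_\beta$ is multiplication by $q_\beta=\sum_iz_i^\beta$, which is invariant under $O(N)$. Therefore $\mathcal H_\ell$ is invariant, and
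\begin{equation}\label{e:fischer}
\mathcal P_\ell=\mathcal H_\ell\oplus\sum_\beta q_\beta\mathcal P_{\ell-2}.
\end{equation}
Let $\Pi=\E\,\Gamma(g_0)$ be the orthogonal projection onto the polynomials invariant under signed permutations.

\begin{lemma}\label{l:gap}
For $T\in O(N)$ and $1\le\ell\le N$,
\[
\|\Pi\,\Gamma(T)\,\Pi\|_{\mathcal H_\ell\to\mathcal H_\ell}\le\bigl(C_k(N/\ell)^{1/4}\eps_T(\ell)\bigr)^\ell .
\]
\end{lemma}

\begin{proof}
If $I$ and $I'$ are the sets of nonzero rows of $\alpha$ and $\alpha'$, then
\[
|\langle\Gamma(T)e_\alpha,e_{\alpha'}\rangle|=|\langle\Gamma(P_{I'}TP_I)e_\alpha,e_{\alpha'}\rangle|\le\eps_T(\ell)^\ell .
\]
It is therefore enough to show that every unit vector $\psi=\sum a_\alpha e_\alpha$ in $\Pi\mathcal H_\ell$ satisfies
\begin{equation}\label{e:l1}
\sum_\alpha|a_\alpha|\le C_k^\ell(N/\ell)^{\ell/8}.
\end{equation}
By invariance under signs, only those $\alpha$ occur in which every row has even degree. So the number $s(\alpha)$ of nonzero rows is at most $\ell/2$. We prove by induction on $s=s(\alpha)$ that
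\begin{equation}\label{e:coef}
|a_\alpha|\le4^s(\ell/N)^{s-\ell/8}.
\end{equation}

Suppose that no row of $\alpha$ has degree two. Then $s\le\ell/4$. Permuting the rows gives at least $\binom Ns\ge(N/\ell)^s$ monomials with the same coefficient. Hence $|a_\alpha|\le(\ell/N)^{s/2}$, which implies \eqref{e:coef}.

Suppose instead that some row $\beta$ of $\alpha$ has degree two. Let $\lambda$ be obtained by replacing that row with zero, and let $\lambda^{(i)}$ be obtained by adding $\beta$ to the $i$th row of $\lambda$. The coefficient of $e_\lambda$ in $\Delta_\beta\psi$ is
\[
\sum_{i=1}^N\sqrt{(\lambda_i+\beta)!/\lambda_i!}\;a_{\lambda^{(i)}}=0 .
\]
At least $N/2$ rows of $\lambda$ vanish, and each contributes $\sqrt{\beta!}\,a_\alpha$. A nonzero row, of degree $r\ge2$, has weight at most $r+2\le2r$, so these weights sum to at most $2\ell$. For such a row $s(\lambda^{(i)})=s-1$. Thus either $a_\alpha=0$, or $|a_\alpha|\le(4\ell/N)|a_{\alpha'}|$ for some $\alpha'$ with $s(\alpha')=s-1$. This completes the induction.

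The number of $\alpha$ with $s(\alpha)=s$ is at most $\binom Ns2^{\ell+ks}$, and $\binom Ns\le N^s/s!\le e^\ell(N/\ell)^s$. Summing \eqref{e:coef} gives \eqref{e:l1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:design}]
We have $\E\,\Gamma(U)=(\Pi\Gamma(T)\Pi)^{48}$. As $\frac13-\frac14=\frac1{12}$, Lemma~\ref{l:gap} gives
\[
\|\E\,\Gamma(U)\|_{\mathcal H_\ell\to\mathcal H_\ell}\le(C_k\Lambda)^{48\ell}(\ell/N)^{4\ell},\qquad1\le\ell\le D.
\]
Consider the function $f(g)=F(gX)$ on $O(N)$. The representations $\mathcal P_\ell$ are self-dual, so by \eqref{e:fischer} the Peter--Weyl expansion
\[
f(g)=\sum_\pi(\dim\pi)\operatorname{tr}\bigl(\widehat f(\pi)\pi(g)\bigr)
\]
contains only irreducible representations that occur in some $\mathcal H_\ell$ with $\ell\le D$. Also $\|\widehat f(\pi)\|\le\|f\|_1$ and $\dim\mathcal H_\ell\le(2ekN/\ell)^\ell$. It follows that
\[
|\E f(U)|\le\|f\|_1\sum_\pi(\dim\pi)^2\|\E\,\pi(U)\|\le\|f\|_1\Bigl(1+\sum_{1\le\ell\le D}\bigl(C(\Lambda,k)\,\ell/N\bigr)^{2\ell}\Bigr).
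\]
The last factor is at most $\frac32$ if $D/N$ is small enough.
\end{proof}

\subsection{Submatrices of a Design}
Let $U$ be a $(1,D)$-design. For unit vectors $x,y$ and even $p\le D$ we have $\E\langle y,Ux\rangle^p\le\frac32(p/N)^{p/2}$. Markov's inequality gives
\[
\PP\bigl(|\langle y,Ux\rangle|>2e\sqrt{u/N}\bigr)\le e^{-u},\qquad1\le u\le D/4.
\]
Take $\frac14$-nets in the spheres of two nonzero subspaces $E,E'$, and use this with $6u$ in place of $u$. With $P_E$ the orthogonal projection, we get
\begin{equation}\label{e:sub}
\PP\bigl(\|P_{E'}UP_E\|>C_0\sqrt{u/N}\bigr)\le e^{-u},\qquad\dim E,\ \dim E'\le u\le D/24 .
\end{equation}
Put $L(s)=s\log(eN/s)$. A union bound over pairs of coordinate subspaces, with $u=4L(s)$, shows that
\begin{equation}\label{e:sparse}
\PP\bigl(\eps_U(s)>2C_0\sqrt{L(s)/N}\bigr)\le e^{-2L(s)},\qquad96L(s)\le D.
\end{equation}
The sum of these probabilities over $s$ is at most $1/N$.

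\section{A Fast Uncertainty Principle: Proof of Theorem~\ref{t:spread}}\label{s:spread}

In this section $N$ is a large power of two, and a design of degree $D$ means a $(1,D)$-design.

\subsection{Raising the Degree}
Proposition~\ref{p:design} asks for the exponent $\frac13$, and \eqref{e:sparse} returns nearly $\frac12$. The difference can be traded for a larger degree.

\begin{lemma}\label{l:boot}
There is an absolute constant $\theta_0\in(0,\frac12)$ such that, for $N^{-3/4}\le\theta\le\theta_0$, a design of degree $\theta N$ and cost $\tau$ yields a design of degree $\theta^{4/5}N$ and cost at most $49(\tau+N)$.
\end{lemma}

\begin{proof}
Let $s_0\le N$ be the largest integer with $96L(s_0)\le\theta N$. Then $s_0\gtrsim\theta N/\log(1/\theta)$. By \eqref{e:sparse} we can fix a value $T$ of the design with $\eps_T(s)\lesssim\sqrt{L(s)/N}\lesssim(s/N)^{1/3}$ for all $s\le s_0$. If $s_0<s\le\theta^{4/5}N$, split each of two $s$-sparse vectors into at most $2s/s_0$ pieces that are $s_0$-sparse. By Cauchy--Schwarz,
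\[
\eps_T(s)\le\frac{2s}{s_0}\eps_T(s_0)\lesssim\frac sN\,\theta^{-1/2}\log\frac1\theta\le\Bigl(\frac sN\Bigr)^{1/3}\theta^{1/30}\log\frac1\theta\lesssim\Bigl(\frac sN\Bigr)^{1/3}.
\]
So Proposition~\ref{p:design} applies with an absolute $\Lambda$, provided $\theta_0^{4/5}\le\theta(\Lambda,1)$.
\end{proof}

The Walsh--Hadamard matrix has $\eps(s)\le s/\sqrt N\le(s/N)^{1/3}$ for $s\le N^{1/4}$, and so yields a design of degree $N^{1/4}$. Apply Lemma~\ref{l:boot} a number of times depending only on $\gamma>0$. We conclude that, for $N\ge N_0(\gamma)$,
\begin{equation}\label{e:global}
\text{there is a design of degree $N^{1-\gamma}$ and cost at most $C_\gamma N\log N$.}
\end{equation}

\subsection{Adding Small Blocks}
Continuing up to degree $\theta_0N$ in this way would cost a power of $\log N$. We use instead small blocks placed on an expander, an arrangement familiar from the Euclidean sections of \cite{GLR}.

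\begin{lemma}\label{l:glue}
Let $b$ be a power of two with $(\log N)^{100}\le b\le\sqrt N$. Let $V\in O(b)$ be a design of degree $\theta_0b$ and cost $\tau_b$, and let $U\in O(N)$ be a design of degree $Nb^{-1/4}$ and cost $\tau$. Then there is $T\in O(N)$, of cost at most $\tau+10(N/b)\tau_b$, with $\eps_T(s)\le\Lambda_0(s/N)^{1/3}$ for all $s$. The constant $\Lambda_0$ is absolute.
\end{lemma}

\begin{proof}
After enlarging the absolute constant, \eqref{e:sub} and \eqref{e:sparse} hold for $V$, with $b$ in place of $N$, without the upper restrictions on $u$ and $s$. Indeed, they are trivial beyond these ranges. In particular, $\langle y,Vx\rangle$ is symmetric and subgaussian with parameter $C|x||y|/\sqrt b$.

Identify the $N$ coordinates with the edges of a $b$-regular bipartite Ramanujan multigraph. The edges at a vertex form a \emph{block}, so that we have a partition into left blocks and a partition into right blocks. For $1\le j\le5$, let the \emph{layer} $B_j$ act by an independent copy of $V$ on each left block if $j$ is odd, and on each right block if $j$ is even. Put $R=B_5\cdots B_1$, let $R'$ be a second such product, and set
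\[
T=(R')^{\mathsf T}UR,
\]
with all factors independent. We show that $T$ has the required property with probability $1-O(1/N)$.

Given $R$ and $R'$, the matrix $T$ is a design of degree $Nb^{-1/4}$. So \eqref{e:sparse} takes care of $s\le Nb^{-1/3}$. It remains to treat the dyadic values of $\rho=s/N$ in $[b^{-1/3},\frac1{16}]$. Fix one, and put
\[
\sigma=\rho^{1/4},\qquad\eta=C\sqrt{\sigma\log(e/\sigma)}.
\]
Let $\mathcal S$ be the family of subspaces $B_5\cdots B_j\R^I$, where $3\le j\le5$ and $|I|=\lfloor Nb^{-1/2}\rfloor$. Define $\mathcal S'$ from $R'$ in the same way. Each of the next two statements fails with probability $O(N^{-2})$.
\begin{enumerate}
\item[(a)] Every one of the $10N/b$ copies of $V$ satisfies $\eps_V(2\sigma b)\le\eta$.
\item[(b)] $\|P_{E'}UP_E\|\le b^{-1/9}\le\rho^{1/3}$ for all $E\in\mathcal S$ and $E'\in\mathcal S'$.
\end{enumerate}
For (a), each copy fails with probability at most $e^{-\sigma b}\le e^{-\sqrt b}$. For (b), condition on the layers, and use \eqref{e:sub} with $u=4L(Nb^{-1/2})\lesssim Nb^{-1/2}\log b$.

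\smallskip
Now follow a fixed unit vector $v_0=x$ through the layers. Given $v_{j-1}$, of norm at most one, let $I_j$ be the union of those blocks of $B_j$ on which $v_{j-1}$ has squared norm greater than $b/(\sigma N)$. There are at most $\sigma N/b$ of them. For $j\ge3$, call a block of $B_{j-1}$ \emph{crowded} if it has more than $2\sigma b$ coordinates in $I_{j-2}$, or more than $2\sigma b$ coordinates in $I_j$. Let $J_j$ be the union of the crowded blocks, and let $J_1=J_2=\emptyset$. By \eqref{e:expander},
\[
|J_j|\le8N/(\sigma b)\le Nb^{-1/2}.
\]
Write $v_{j-1}=f_j+h_j+w_j$, the three terms being the restrictions to the complement of $I_j$, to $I_j\cap J_j$, and to $I_j\setminus J_j$. Continue with $v_j=B_jw_j$, which is supported on $I_j$.

For $j\ge3$, the vector $w_{j-1}$ is a restriction of $v_{j-2}$, so it is supported on $I_{j-2}$. On a block of $B_{j-1}$ that is not crowded, $w_j$ is therefore obtained from $w_{j-1}$ by a submatrix with at most $2\sigma b$ rows and columns. On the crowded blocks $w_j$ vanishes. By (a), $|w_j|\le\eta|w_{j-1}|$ for $j=3,4,5$, and so $|v_5|\le\eta^3$. We have obtained
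\[
Rx=f+h+v_5,\qquad f=\sum_{j=1}^5B_5\cdots B_jf_j,\qquad h=\sum_{j=3}^5B_5\cdots B_jh_j .
\]
Each term of $h$ has norm at most one, and lies in a member of $\mathcal S$.

If $z$ is independent of the layers of $R$ and $|z|\le3$, then $\langle z,f\rangle$ is subgaussian with parameter $C/\sqrt{\sigma N}$. To see this for the $j$th term, condition on $z$ and on all layers except $B_j$. This fixes $f_j$ and $z'=(B_5\cdots B_{j+1})^{\mathsf T}z$. Then $\langle z',B_jf_j\rangle$ is a sum over blocks $Q$ of independent symmetric subgaussian variables, whose squared parameters add up to
\[
\frac Cb\sum_Q|P_Qz'|^2|P_Qf_j|^2\lesssim\frac1{\sigma N}.
\]

For a second unit vector $y$, decompose $R'y=f'+h'+v_5'$ in the same way. When (a) and (b) hold,
\[
|\langle y,Tx\rangle|\le|\langle R'y,Uf\rangle|+|\langle f',Uh\rangle|+9\rho^{1/3}+4\eta^3 .
\]
The first two terms are subgaussian with parameter $C/\sqrt{\sigma N}$, since $U^{\mathsf T}R'y$ is independent of the layers of $R$, and $Uh$ is independent of those of $R'$. Let $x$ and $y$ run through $\frac14$-nets of the spheres of the $s$-dimensional coordinate subspaces. There are at most $e^{7L(s)}$ such pairs. So with probability $1-O(N^{-2})$,
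\[
\eps_T(s)\lesssim\sqrt{\rho\log(e/\rho)/\sigma}+\rho^{1/3}+\eta^3\lesssim\rho^{3/8}\log^{3/2}(e/\rho)+\rho^{1/3}\lesssim\rho^{1/3}.\qedhere
\]
\end{proof}

\subsection{The Recursion}
Let $Nt(N)$ be the least cost of a design of degree $\theta_0N$ in $O(N)$. Haar measure shows that $t(N)$ is finite. Take the matrix of Lemma~\ref{l:glue} and apply Proposition~\ref{p:design}, obtaining a design of degree $\theta(\Lambda_0,1)N$. An absolutely bounded number of applications of Lemma~\ref{l:boot} brings the degree up to $\theta_0N$. Thus
\[
t(N)\le C_1\bigl(t(b)+\tau/N+1\bigr),
\]
with an absolute $C_1\ge1$. Only now do we choose $b$, as the largest power of two not exceeding $N^{1/(2C_1)}$. By \eqref{e:global} we can take $\tau\lesssim N\log N$. For $N$ above an absolute threshold we have
\[
t(N)\le C_1t(b)+C\log N,\qquad C_1\log b\le\tfrac12\log N.
\]
Induction gives $t(N)\lesssim\log N$. Hence the matrix of Lemma~\ref{l:glue} has cost $O(N\log N)$. This proves Theorem~\ref{t:spread}, which is trivial for bounded $N$. \qed

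\section{Gaussian Domination: Proof of Theorem~\ref{t:main}}\label{s:density}

We may assume that $n\ge k$. Let $N$ be the least power of two with $m+n\le\kappa N$, where $\kappa>0$ will be taken small in terms of $k$. In particular $N$ is large. All other constants in this section may depend on $k$, but not on $\kappa$. For matrices, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ are the Hilbert--Schmidt norm and inner product. A \emph{frame} is a matrix with $k$ orthonormal columns. We regard $\R^n$ as a coordinate subspace of $\R^N$.

The matrix has three ingredients.
\begin{enumerate}
\item A $(k,\theta N)$-design $U\in O(N)$ of cost $O(N\log N)$, where $\theta=\theta(k)>0$. It is provided by Theorem~\ref{t:spread} and Proposition~\ref{p:design}.
\item The map $R:\R^N\to\R^{N/2}$ given by $(Rz)_i=z_i\cos\phi_i+z_{i+N/2}\sin\phi_i$, with independent uniform angles $\phi_i$.
\item The isometry $\Theta:\R^m\to\R^{N/2}$ formed by the first $m$ columns of the matrix of Theorem~\ref{t:spread} in dimension $N/2$.
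\end{enumerate}
Put
\begin{equation}\label{e:A}
A=\sqrt N\,\Theta^{\mathsf T}RU\big|_{\R^n}.
\end{equation}
This is $\sqrt N$ times a corner of an orthogonal matrix of cost $O(N\log N)$. We show that it becomes $k$-dominated after conditioning on one event of probability at least $1-e^{-cN}$.

\subsection{Regular Frames}
For a frame $Z\in\R^{N\times k}$ and $\xi\in\R^{m\times k}$, let $W=\Theta\xi$, and define in terms of the rows
\[
\Phi(Z,\xi)=\sum_{i\le N/2}\min\bigl\{|\langle Z_i,W_i\rangle|,\ 1/N\bigr\}.
\]
Call $Z$ \emph{regular} if $\Phi(Z,\xi)\ge c_1$ whenever $|\xi|=1$, with $c_1$ as in the next lemma.

\begin{lemma}\label{l:regular}
There are $c_1,c_2>0$ such that, with probability at least $1-e^{-c_2N}$, the frame $UX$ is regular for every frame $X\in\R^{n\times k}$. The same holds with $O$ in place of $U$.
\end{lemma}

\begin{proof}
Haar measure is a design, so it is enough to treat $U$. Choose a constant $a_1$, a negative power of two, so small that $\|P_I\Theta\|^2\le\frac12$ for $|I|\le a_1N$. Theorem~\ref{t:spread} allows this once $\kappa\le a_1$. By \eqref{e:sparse}, there is a smaller such constant $a_2$ for which
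\begin{equation}\label{e:top}
k\,\eps_U(a_2N)^2\le a_1/4
\end{equation}
with probability at least $1-e^{-cN}$. We require $\kappa\le a_2$.

Fix $X$ and $\xi$ with $|\xi|=1$, and let $I$ index the $a_1N$ longest rows of $W$. The other rows carry at least half of $|W|^2=1$, so $|W_i|^2\ge1/N$ for $i\in I$. Consider the quadratic polynomial
\[
Q(Z)=\sum_{i\in I}\langle Z_i,W_i\rangle^2/|W_i|^2 .
\]
The variable $Q(OX)$ has mean $a_1$, and $Q$ is $2\sqrt k$-Lipschitz on frames. By \eqref{e:levy} and the design property,
\[
\E\bigl(Q(UX)-a_1\bigr)^p\le\tfrac32(Cp/N)^{p/2}
\]
for even $p\le\theta N/2$. Taking $p$ to be a small multiple of $N$, we find that $Q(UX)\ge a_1/2$ with probability at least $1-e^{-cN}$.

By \eqref{e:top}, the $a_2N$ largest terms of $Q(UX)$ add up to at most $a_1/4$. The others add up to at least $a_1/4$, so each of the largest terms is at least $a_1/(4N)$. Therefore $\Phi(UX,\xi)\ge a_2\sqrt{a_1}/2=:2c_1$.

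Finally, Cauchy--Schwarz gives
\[
|\Phi(UX,\xi)-\Phi(UX',\xi')|\le|X-X'|+\sqrt k\,|\xi-\xi'|.
\]
So it suffices to have the bound $2c_1$ on a net of $C^{m+n}\le C^{\kappa N}$ pairs $(X,\xi)$. For small $\kappa$ the union bound succeeds.
\end{proof}

\subsection{The Conditional Density is Nearly a Polynomial}
Fix a frame $Z$, and consider $Y=\sqrt N\,\Theta^{\mathsf T}RZ$, a random element of $\R^M$, where $M=mk$. Its characteristic function is a product of Bessel functions,
\[
\varphi_Z(\xi)=\prod_{i\le N/2}J_0(\sqrt N\,r_i),\qquad r_i^2=\langle Z_i,W_i\rangle^2+\langle Z_{i+N/2},W_i\rangle^2 .
\]
We have $|J_0(t)|\le(1+t^2)^{-c}$, because $J_0(t)=1-t^2/4+O(t^4)$, $|J_0(t)|<1$ for $t\ne0$, and $J_0(t)=O(|t|^{-1/2})$. If $Z$ is regular, then $r_i\ge c_1|\xi|/N$ for at least $c_1N/2$ indices. Hence
\begin{equation}\label{e:decay}
|\varphi_Z(\xi)|\le(1+c_1^2|\xi|^2/N)^{-cN}.
\end{equation}

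Let $B\subset\R^M$ be the ball of radius $\theta\sqrt N/(10\sqrt k)$ about the origin. Its volume is at most $(CN/M)^{M/2}\le e^{\nu N}$, where $\nu\to0$ as $\kappa\to0$. Summing \eqref{e:decay} over dyadic shells, we get for small $\kappa$
\begin{equation}\label{e:tail}
\int_{\xi\notin B}|\varphi_Z(\xi)|\,d\xi\le e^{\nu N}\sum_{j\ge0}2^{(j+1)M}(1+c4^j)^{-cN}\le e^{-c'N}.
\end{equation}
So for regular $Z$, the vector $Y$ has a continuous density $p(y,Z)$, given by Fourier inversion. Set $p(y,Z)=0$ if $Z$ is not regular.

Now define a real polynomial in $Z$, of degree at most $\theta N$, by
\[
F_y(Z)=(2\pi)^{-M}\operatorname{Re}\int_Be^{-\mathrm i\langle\xi,y\rangle}\ \E_R\sum_{0\le j\le\theta N}\frac{(\mathrm i\langle\xi,Y\rangle)^j}{j!}\,d\xi .
\]
For every frame $Z$ we have $|Y|\le\sqrt{kN}$, so $|\langle\xi,Y\rangle|\le\theta N/10$ on $B$. The truncated series is then within $e^{-\theta N}$ of the exponential. It follows that $|F_y|\le2e^{\nu N}$ on all frames. On regular frames, \eqref{e:tail} gives $|F_y(Z)-p(y,Z)|\le e^{-c'N}+e^{(\nu-\theta)N}$. By Lemma~\ref{l:regular}, there is thus a $c_3>0$ such that, for small $\kappa$, every $y$, and every frame $X\in\R^{n\times k}$,
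\[
\E|F_y(Z)-p(y,Z)|\le e^{-c_3N}\qquad\text{for both $Z=UX$ and $Z=OX$.}
\]
We apply the design property to $F_y$, and use that $p\ge0$:
\begin{equation}\label{e:compare}
\E\,p(y,UX)\le\tfrac32\E|F_y(OX)|+e^{-c_3N}\le\tfrac32\E\,p(y,OX)+3e^{-c_3N}.
\end{equation}

\subsection{Comparison with the Gaussian Density}
Let $\gamma$ be the standard gaussian density on $\R^M$. The matrix $\Theta^{\mathsf T}R$ has orthonormal rows. So for $Z=OX$, the matrix $Y$ is distributed as $\sqrt N$ times the $m\times k$ corner of $O$. By Lemma~\ref{l:corner}, for small $\kappa$,
\begin{equation}\label{e:haar}
\E\,p(y,OX)\le1.1\,\gamma(y)\qquad\text{for almost every }y.
\end{equation}

It remains to remove the additive term in \eqref{e:compare}. Let $\Omega$ be the intersection of the event of Lemma~\ref{l:regular} with the event $\|A\|^2\le c_3N/k$. It does not depend on $X$. Conditioning on $R$, and using \eqref{e:sub} with $u$ a small multiple of $N$, we see that $\PP(\Omega)\ge1-e^{-cN}\ge\frac78$. On $\Omega$ we have $|AX|^2\le c_3N$. For $|y|^2\le c_3N$ and small $\kappa$,
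\[
\gamma(y)\ge(2\pi)^{-M/2}e^{-c_3N/2}\ge30e^{-c_3N}.
\]
Together with \eqref{e:compare} and \eqref{e:haar}, this gives for every Borel set $E$
\[
\PP(AX\in E,\ \Omega)\le\int_{E\cap\{|y|^2\le c_3N\}}\E\,p(y,UX)\,dy\le\tfrac74\int_E\gamma(y)\,dy .
\]
Hence $\PP(AX\in E\mid\Omega)\le2\,\PP(GX\in E)$. Any $k$ vectors are linear combinations of the columns of some frame $X$. So the matrix $A$, conditioned on $\Omega$, is $k$-dominated. \qed

\begin{remark}
The law of $A$ involves some fixed matrices, selected in Lemmas~\ref{l:boot} and~\ref{l:glue}. These need not be searched for. In dimension $N'$ a random selection succeeds with probability $1-O(1/N')$, and boundedly many selections are made in each dimension visited by the recursion. If the recursion is stopped at a large absolute threshold, all of them succeed with probability at least $0.99$. Nor does one have to test $\Omega$: dropping the conditioning adds at most $e^{-cN}$ to the failure probabilities in our theorems.
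\end{remark}

\section{The Embeddings: Proofs of Theorems~\ref{t:linear} and~\ref{t:bit}}\label{s:embed}

The rows of $A$ are not independent. We therefore arrange the proofs so that every probability estimate concerns the images of at most four vectors.

\subsection{Linear Embeddings}
Let $Y_x=\|Ax\|-|x|\,\E\|g\|$. The increment $Y_x-Y_y$ is a function of $(Ax,Ay)$. By Lemma~\ref{l:sch} and domination,
\[
\PP\bigl(|Y_x-Y_y|>Cb\sqrt u\,|x-y|\bigr)\le4e^{-u}.
\]
Theorem~\ref{t:linear} follows from Theorem~\ref{t:chain}, applied on $K\cup\{0\}$.

For the $\ell^2$ norm, $b=1$ and $\E\|g\|\simeq\sqrt m$. For the $\ell^1$ norm, $b=\sqrt m$ and $\E\|g\|\simeq m$. In both cases the relative error is $O((\omega(K)+\sqrt u)/\sqrt m)$. Corollary~\ref{c:JL} follows on taking for $K$ the normalized differences of the $p$ points, the set $K_s$, and the sphere. Their squared widths are $O(\log p)$, $O(s\log(en/s))$ and $O(n)$.

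\subsection{The One Bit Map}
As in \cite{BL}, we control a net by the hemisphere process. As in \cite{OR}, we treat the neighborhoods of the net points by their gaussian widths.

Put $h=\min\{H(K),\delta^{-1/2}\omega(K)\}$ and $\varphi(x)=\sgn(Ax)$. After rescaling $\delta$, it suffices to prove the $C\delta$-RIP, with probability $1-Ce^{-\delta^2m}$, under the assumptions $\delta\le\frac1{10}$ and $\delta^2m\ge\max\{h^2,1\}$.

Let $K_0$ be a maximal $\delta$-separated subset of $(K,d)$, and for $a\in K_0$ let $K(a)=\{x\in K:d(x,a)\le\delta\}$. Recall that $2d(x,y)\le|x-y|\le\pi d(x,y)$. On $K_0$ we thus have $d(x,y)\le|x-y|^2/\delta$, and on $K(a)$ we have $|x-y|^2\lesssim\delta\,d(x,y)$. The Sudakov--Fernique inequality and Sudakov's lower bound give
\begin{equation}\label{e:widths}
H(K_0)\le h,\qquad\omega(K(a))\lesssim\sqrt\delta\,h,\qquad\log|K_0|\lesssim h^2/\delta\le\delta m .
\end{equation}

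For $x,y\in K_0$, let $S_{x,y}=d_H(\varphi(x),\varphi(y))-d(x,y)$. When $A=G$, the increment $S_{x,y}-S_{x',y'}$ is an average of $m$ independent centered variables, bounded by two, with variance at most $d(x,x')+d(y,y')$. By Bernstein's inequality and domination,
\[
\PP\Bigl(|S_{x,y}-S_{x',y'}|>C\sqrt{\tfrac um\bigl(d(x,x')+d(y,y')\bigr)}+C\tfrac um\Bigr)\le4e^{-u}.
\]
Apply Theorem~\ref{t:chain} on $K_0\times K_0$ with $u=\delta^2m$. The comparison process is $C(\zeta_x+\zeta'_y)/\sqrt m$, where $\zeta'$ is an independent copy of $\zeta$. As $S_{x,x}=0$, we obtain from \eqref{e:widths} that, with probability at least $1-e^{-\delta^2m}$,
\begin{equation}\label{e:net}
\sup_{x,y\in K_0}|S_{x,y}|\lesssim\delta .
\end{equation}

Next fix $a\in K_0$. Write $x\in K(a)$ as $x=\langle x,a\rangle a+t$, so that $t\perp a$, $|t|\le\pi\delta$ and $\langle x,a\rangle\ge\frac12$. The set $\mathcal T$ of these $t$ contains $0$, and $\omega(\mathcal T)\le\omega(K(a))$. Define weights and a norm on $\R^m$ by
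\[
w_j=\frac1{\max\{|(Aa)_j|,\delta\}},\qquad\|z\|_w^2=\sum_jw_j^2z_j^2 .
\]
If $\varphi(x)$ and $\varphi(a)$ differ at $j$, then $|(At)_j|\ge\frac12|(Aa)_j|$. So either $w_j=1/\delta$ or $w_j|(At)_j|\ge\frac12$. Consequently,
\begin{equation}\label{e:flips}
m\,d_H(\varphi(x),\varphi(a))\le\delta^2|w|^2+4\|At\|_w^2 .
\end{equation}

Let $u=\delta m+\log|K_0|\lesssim\delta m$. When $A=G$, the variables $\delta^2w_j^2$ are independent, lie in $[0,1]$, and have mean $O(\delta)$. By Bernstein's inequality and domination, $\delta^2|w|^2\lesssim\delta m$ with probability at least $1-4e^{-u}$.

Set $Y_t=\|At\|_w-|t|\,\E_g\|g\|_w$. When $A=G$, the restriction of $G$ to $a^\perp$ is independent of $w$, and Lemma~\ref{l:sch} applies conditionally on $w$, with $b=1/\delta$. The increment $Y_t-Y_{t'}$ is a function of $(Aa,At,At')$, so its tail bound passes to $A$. By Theorem~\ref{t:chain}, with probability at least $1-e^{-u}$,
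\[
\sup_{t\in\mathcal T}\|At\|_w\lesssim\delta|w|+\delta^{-1}\bigl(\sqrt\delta\,h+\delta\sqrt u\bigr)\lesssim\delta|w|+\sqrt{\delta m}.
\]
Insert these bounds in \eqref{e:flips}, and take a union bound over $K_0$. With probability at least $1-5e^{-\delta m}$, we have $d_H(\varphi(x),\varphi(a))\lesssim\delta$ for all $a\in K_0$ and $x\in K(a)$. The sets $K(a)$ cover $K$, so \eqref{e:net} and the triangle inequality prove Theorem~\ref{t:bit}. \qed

\section{Background on Processes, Haar Measure and Expanders}\label{s:back}

\subsection{Chaining}
The following statement combines Talagrand's majorizing measure theorem \cite{Ta} with the tail bound of \cite[Theorem 3.5]{Di}, where the second metric is taken to be discrete.

\begin{theorem}\label{t:chain}
Let $(X_t)_{t\in\mathcal T}$ be a centered gaussian process, with metric $\varrho(s,t)=\|X_s-X_t\|_2$. Let $\beta\ge0$, and let $(Y_t)$ be a separable process with
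\[
\PP\bigl(|Y_s-Y_t|>\sqrt u\,\varrho(s,t)+\beta u\bigr)\le4e^{-u},\qquad u>0.
\]
Then for $u\ge1$, with probability at least $1-e^{-u}$,
\[
\sup_{s,t}|Y_s-Y_t|\lesssim\E\sup_{s,t}(X_s-X_t)+\sqrt u\,\sup_{s,t}\varrho(s,t)+\beta(u+\log|\mathcal T|).
\]
The last term is absent if $\beta=0$.
\end{theorem}

The next lemma is due to Schechtman \cite{Sch}. For this form see \cite[\S11.1]{Ve}.

\begin{lemma}\label{l:sch}
Let $\|\cdot\|\le b|\cdot|$ be a norm on $\R^m$, and let $Y_x=\|Gx\|-\E\|Gx\|$. Then $\PP(|Y_x-Y_y|>Cb\sqrt u\,|x-y|)\le2e^{-u}$ for all $x,y\in\R^n$ and $u>0$.
\end{lemma}

\subsection{Haar Measure}
Let $X\in\R^{N\times k}$ be a frame, with $k<N$. Concentration of measure on $SO(N)$, see \cite[Chapter 5]{Me}, gives for every $1$-Lipschitz function $f$ on frames
\begin{equation}\label{e:levy}
\|f(OX)-\E f(OX)\|_p\le C\sqrt{p/N},\qquad p\ge1.
\end{equation}

A bound of the following kind goes back to Diaconis, Eaton and Lauritzen \cite{DEL}. We include the computation.

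\begin{lemma}\label{l:corner}
Let $v=(m+k+1)/N<1$. The density of $\sqrt N$ times the $m\times k$ corner of $O$ is at most $(1-v)^{-k(k+1)/2}$ times the standard gaussian density.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_k$ be the eigenvalues of $y^{\mathsf T}y/N$. By the formula for the density of the corner \cite[Chapter 7]{Ea}, the ratio of the two densities at $y$ is
\[
\prod_{j=1}^k\frac{\Gamma\bigl(\frac{N-j+1}2\bigr)}{(N/2)^{m/2}\,\Gamma\bigl(\frac{N-m-j+1}2\bigr)}\cdot(1-u_j)^{(N-m-k-1)/2}e^{Nu_j/2}
\]
if all $u_j<1$, and zero otherwise. Put $\chi(u)=u+(1-u)\log(1-u)$, so that $\chi'(u)=-\log(1-u)$. Since $(\log\Gamma)'(t)\le\log t$, each quotient is at most $\exp(-\frac N2\chi(m/N))$. The factor that follows it is largest at $u_j=v$, where it equals $\exp(\frac N2\chi(v))$. Finally, $\frac N2(\chi(v)-\chi(m/N))\le\frac{k+1}2\chi'(v)$.
\end{proof}

\subsection{Expanders}
For every $b\ge3$ and every number $N/b$ of vertices on each side, there is a $b$-regular bipartite multigraph whose biadjacency matrix $M$ has norm at most $2\sqrt{b-1}$ on the vectors of mean zero \cite{MSS}. Let $\mathcal A$ be a set of at most $\sigma N/b$ vertices on one side. The vector $M\mathbf 1_{\mathcal A}$ has mean at most $\sigma b$, and its squared distance from its mean is at most $4b|\mathcal A|\le4\sigma N$. By Chebyshev's inequality,
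\begin{equation}\label{e:expander}
\#\{\text{vertices with more than $2\sigma b$ edges to }\mathcal A\}\le\frac{4N}{\sigma b^2}.
\end{equation}

\end{document}
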